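# Uniqueness and existence of equilibrium in the continuous-time Kyle model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the continuous-time Kyle–Back model has exactly one equilibrium pricing rule among all square-integrable nonanticipative functionals of the order flow. No Markov property, monotonicity, continuity or inconspicuousness is assumed. This follows from a general theorem for any number of assets, any flow of private information, and terminal payoffs that are convex in the insider's position. The theorem identifies the only possible equilibrium price through a causal optimal transport problem. With any positive quadratic trading cost, an equilibrium always exists. Without costs, one exists exactly when the transport problem is solved by a trading strategy. This holds for linear payoffs whenever news arrives at finitely many dates, but it can fail in general. In every case, equilibrium pricing rules converge as the cost vanishes.

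## 1. Introduction

In the model of Kyle [K] and Back [B], an insider trades among Brownian noise traders, and competitive market makers set prices from the total order flow.

**What was known about uniqueness.** Back [B] proved uniqueness within a class of Markov rules $H(t,Y_t)$. Cho [Cho] extended this to a class of rules based on weighted order flow. Qiao and Zhang [QZ] gave the first result without such a restriction. It requires a short horizon and a trading cost that keeps the optimal rate bounded. They note in their Remark 2.3 that general uniqueness is unclear even in Kyle's original continuous-time model. Monteiro and Tourky [MT] recently settled the separate one-period problem.

**What was known about existence.** Equilibria have been constructed for:

- static information and several assets [BCEL];
- special dynamic signals [BP, CCD];
- an activist with a Gaussian initial stake [BCFLL];
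- static information and quadratic costs [Ç], with convergence as the cost vanishes [AC].

Chhaibi, Ekren, Noh and Vy [CENV] unified the frictionless cases using a static transport problem and a backward SPDE. They showed that this equation is not solvable in general, and suggested that the missing constraint is causality in the sense of [L]. Causal transport has since motivated a conditional existence theorem for Gaussian values with stochastic liquidity [ENV]. The transport problem itself was analysed for finite-state Markov sources in [BBEZ].

**What is new.** Theorem A settles uniqueness in the Kyle–Back model. Theorem B confirms the suggestion of [CENV] and proves uniqueness of the pricing rule for arbitrary information flows and convex payoffs. Theorem C gives existence on any horizon, with no Gaussian or Markov structure. Proposition D shows that frictionless equilibria may not exist and that path-dependent prices cannot be avoided.

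The proof rests on three observations.

1. An insider whose expected order is always zero pays nothing on average, whatever the pricing rule. She can therefore secure the value of the transport problem.
2. Against rational prices she cannot earn more than this value.
3. Exactly one pricing rule holds her to this value.

## 2. Model and results

### Data

Fix $T>0$ and $n\ge1$. Let $C$ be the space of continuous paths $[0,T]\to\mathbb R^n$ starting at $0$. It carries the supremum norm $\|\cdot\|$, the canonical filtration $(\mathcal C_t)$ and Wiener measure $\mathbb W$.

The private signal $S$ has law $\mu$ on a Polish space $\mathsf S$. The insider learns it through an **arbitrary** filtration $(\mathcal G_t)$ of sub-σ-fields of the Borel σ-field.

If she buys $x$ shares in total, she receives $V(x,S)$ at time $T$. We assume that $V$ is Borel, convex and differentiable in $x$, that $V(0,\cdot)\in L^1(\mu)$, and that
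$$|\nabla V(x,s)|\le \eta(s)+g(|x|).$$
Here $\eta\in L^2(\mu)$, and $g$ is nondecreasing with $0\le g(r)\le ce^{cr}$ for some $c$.

The payoff is *linear* if $V=x\cdot v(S)$ with $v\in L^2$, and then we take $g=0$. The payoffs $V(\beta+x,S_T)$ of [CENV] are obtained by including the initial stake $\beta$ in the signal.

### Strategies and prices

On $\mathsf S\times C\times C$, the coordinates $(S,Z,Y)$ are the signal, the noise demand and the total order flow. The insider's demand is $X=Y-Z$. Put
$$\mathcal F_t=\mathcal G_t\otimes\mathcal C_t\otimes\mathcal C_t,\qquad \mathcal Y_t=\sigma(Y_s:s\le t),\qquad \xi=\nabla V(X_T,S).$$

A **plan** is a probability $Q$ on this space under which $(S,Z)\sim\mu\otimes\mathbb W$ and, for every $t$,
$$\mathcal F_t\text{ is conditionally independent of }(S,Z)\text{ given }\mathcal G_t\vee\sigma(Z_s:s\le t).\tag{1}$$
This is causality: the insider may randomize but cannot anticipate.

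Plans form a convex set. Under a plan, $Z$ is a Brownian motion for $(\sigma(S)\vee\mathcal F_t)$. Replacing $Y$ by another adapted $C$-valued process gives another plan.

A **strategy** is a plan with the following two properties.

- **(S1)** $X_t=\int_0^tA_s\,ds$, and both $\int_0^T|A_t|\,dt$ and $g(\|X\|)$ are in $L^2(Q)$.
- **(S2)** For each $t<T$, the law of $Y$ is absolutely continuous with respect to $\mathbb W$ on $\mathcal C_t$.

Condition (S1) excludes doubling strategies. Condition (S2) is automatic if $\int_0^t|A_s|^2ds<\infty$ a.s. for all $t<T$ [LS, Ch. 7]. The classical bridge strategies satisfy both.

A **pricing rule** is any element of
$$\mathbb L^2=\{P\in L^2([0,T]\times C,\,dt\otimes\mathbb W;\,\mathbb R^n):P\text{ predictable}\}.$$
Square integrability under pure noise is the usual requirement [B, CENV]. By (S2), $P_t(Y)$ is well defined $dt\otimes Q$-a.e. under every strategy.

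### Equilibrium

Define the energy $\mathcal E(x)=\frac12\int_0^T|\dot x_t|^2dt$, with value $+\infty$ if $x$ is not absolutely continuous. Fix a cost parameter $\varepsilon\ge0$, and use the convention $0\cdot\infty=0$. The classical model is $\varepsilon=0$. Set
$$\Phi_\varepsilon(Q)=\mathbb E^Q[V(X_T,S)-\varepsilon\mathcal E(X)],\qquad 
J_\varepsilon(P,Q)=\Phi_\varepsilon(Q)-\mathbb E^Q\!\int_0^TP_t(Y)\cdot A_t\,dt .$$
A strategy is *admissible* for $P$ if $\mathbb E^Q\int|P_t(Y)\cdot A_t|\,dt<\infty$. Suprema of $J_\varepsilon(P,\cdot)$ are taken over admissible strategies.

A pair $(P,Q)$ is an **equilibrium** if $Q$ attains this supremum and $P$ is *rational* for $Q$:
$$P_t(Y)=\mathbb E^Q[\xi\mid\mathcal Y_t]\quad\text{for a.e. }t.$$
This is the rationality condition of [CENV]. For linear payoffs it reads $P_t=\mathbb E[v\mid\mathcal Y_t]$. Strategies can be pasted on sets in $\mathcal G_0$, so optimality is equivalent to optimality conditional on $\mathcal G_0$.

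Let $\Pi$ be the set of *inconspicuous* plans, meaning those with $Y\sim\mathbb W$. The causal transport problem is
$$\mathcal V_\varepsilon=\sup_{\pi\in\Pi}\Phi_\varepsilon(\pi).\tag{T}$$
For $\pi\in\Pi$, let $P^\pi$ be the pricing rule that is rational for $\pi$.

### Results

The Kyle–Back model has $\varepsilon=0$ and $V=x\cdot v$, where $S=v\in L^2$ is known to the insider at time $0$. Brenier's theorem [Br] gives a convex $\phi$ whose gradient maps $N(0,T\,\mathrm{Id})$ to the law of $v$. A coupling $(y,v)$ of these two laws maximizes $\mathbb E[v\cdot y]$ if and only if $v=\nabla\phi(y)$ a.s. The known equilibrium rule [B, BCEL] is
$$H(t,y)=\mathbb E\,\nabla\phi(y+Z_T-Z_t).$$

**Theorem A (uniqueness in the Kyle–Back model).**

1. Every equilibrium has the pricing rule $P_t(Y)=H(t,Y_t)$.
2. Suppose the law of $v$ is not carried by an affine hyperplane. Then in every equilibrium $Y$ is a Brownian motion and $v=\nabla\phi(Y_T)$. In particular, the joint law of value, order flow and price is unique.
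3. Under the same hypothesis, exactly one equilibrium strategy has the nonanticipative feedback form $A_t=a_t(v,Y)$. It is
$$A_t=\frac{\mathbb E[Y_T\mid v,\mathcal Y_t]-Y_t}{T-t},\tag{2}$$
computed under the law in part 2.

For $n=1$ and $v\sim N(p_0,\lambda^2T)$, this is Kyle's solution $P_t=p_0+\lambda Y_t$, $A_t=(v-P_t)/(\lambda(T-t))$.

The qualifications in parts 2 and 3 are needed. If $v$ lies in a hyperplane, there is a riskless portfolio that can be traded freely. Outside the feedback form, different strategies can produce the same prices [CENV, §6.3].

**Theorem B (the general model).** Let $\varepsilon\ge0$.

1. Problem (T) has a maximizer. All maximizers $\pi$ give the same rule $P^\pi$, which we denote by $P^\varepsilon$.
2. Every pricing rule satisfies $\sup_QJ_\varepsilon(P,Q)\ge\mathcal V_\varepsilon$. Equality holds if and only if $P=P^\varepsilon$.
3. Every equilibrium has pricing rule $P^\varepsilon$ and expected profit $\mathcal V_\varepsilon$.
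4. An equilibrium exists if and only if some maximizer of (T) is a strategy. Every such maximizer forms an equilibrium with $P^\varepsilon$.

**Theorem C (existence and vanishing costs).**

1. For every $\varepsilon>0$ an equilibrium exists, and the equilibrium strategies are exactly the maximizers of (T). If the payoff is linear, there is exactly one equilibrium.
2. Let $\varepsilon=0$ and let the payoff be linear. If $\mathcal G_t$ is constant on each interval $[t_j,t_{j+1})$ of a finite partition of $[0,T)$, then an equilibrium exists.
3. In any model, let $(P^\varepsilon,Q^\varepsilon)$ be equilibria for $\varepsilon>0$. As $\varepsilon\downarrow0$,
$$P^\varepsilon\to P^0\text{ in }\mathbb L^2,\qquad \mathcal V_\varepsilon\to\mathcal V_0,\qquad J_0(P^0,Q^\varepsilon)\to\sup_QJ_0(P^0,Q).$$

By part 3, every frictionless model has arbitrarily accurate approximate equilibria, all with the one rule $P^0$.

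**Proposition D (two obstructions).** Let $n=1$ and $\varepsilon=0$.

1. Suppose the insider observes a Brownian motion $W$ with $W_0=0$ as it evolves, and $V=xW_T$. Then no equilibrium exists.
2. Suppose $S=\beta$ is known at time $0$, and $V=U(\beta+x)$ with $U$ strictly convex. If $P^0_t(Y)$ is a function of $(t,Y_t)$, then $\beta$ is Gaussian or constant.

Thus the activist model of [BCFLL], with strictly convex payoff, has no Markov equilibrium for any non-Gaussian stake.

Throughout, there is one risk-neutral insider, noise volatility is constant, and trading is absolutely continuous. We do not cover the non-quadratic costs of [QZ] or the stochastic liquidity of [ENV].

## 3. Preliminaries

A plan is **tame** if the law of $Y$ is at most $m\mathbb W$ for some constant $m$. It has **finite energy** if $\mathbb E\,\mathcal E(X)<\infty$.

Under a tame plan, $\|X\|\le\|Y\|+\|Z\|$ has all exponential moments. So a tame plan of finite energy is a strategy. By Cauchy–Schwarz, it is admissible for every pricing rule.

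The assumptions on $V$ give
$$|V(x,s)|\le|V(0,s)|+|x|\big(\eta(s)+g(|x|)\big).\tag{3}$$
The laws of $S$, $Z$ and $Y$ are fixed on $\Pi$. Hence $V(X_T,S)$ and $|\xi|^2$ are uniformly integrable over $\Pi$.

**Lemma 1.** Let $F\in\mathbb L^2$. Suppose $Y^k$ and $\tilde Y^k$ have laws at most $2\mathbb W$, and $\|Y^k-\tilde Y^k\|\to0$ in probability. Then $\mathbb E\int|F_t(Y^k)-F_t(\tilde Y^k)|^2dt\to0$.

*Proof.* This is clear for bounded Lipschitz functions on $[0,T]\times C$. These are dense in $L^2(dt\otimes\mathbb W)$, and the bound on the laws controls the approximation error uniformly in $k$. ∎

**Lemma 2.** The set $\Pi$ is weakly compact. On $\Pi$, $\Phi_0$ is continuous and $\Phi_\varepsilon$ is upper semicontinuous. Thus $\mathcal V_\varepsilon$ is finite and attained.

*Proof.* The couplings of $\mu\otimes\mathbb W$ with $\mathbb W$ form a weakly compact set. Since the first marginal is fixed, the integral of a bounded function that is measurable in $(s,z)$ and continuous in $y$ is continuous on this set [JM].

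Condition (1) is equivalent to
$$\mathbb E\big[f_1(Y)\,\big(f_2-\mathbb E_{\mu\otimes\mathbb W}[f_2\mid\mathcal G_t\otimes\mathcal C_t]\big)(S,Z)\big]=0$$
for all bounded continuous $\mathcal C_t$-measurable $f_1$ and all bounded Borel $f_2$. So $\Pi$ is closed.

Uniform integrability gives continuity of $\Phi_0$. The energy is nonnegative and lower semicontinuous on $C$. Finally, the plan $Y=Z$ shows that $\mathcal V_\varepsilon>-\infty$. ∎

## 4. Rational prices cap the profit

For a strategy $Q$, let $\bar A_t=\mathbb E[A_t\mid\mathcal Y_t]$, taken in a predictable version. Put
$$\bar X_t=\int_0^t\bar A_s\,ds,\qquad I=Y-\bar X,\qquad \hat Q=\text{law of }(S,Z,I).$$

**Lemma 3.** The process $I$ is a $(\mathcal Y_t)$-Brownian motion, and $\hat Q$ is a strategy in $\Pi$. Also, $Q\in\Pi$ if and only if $\bar A=0$. If $P$ is rational for $Q$, then $Q$ is admissible for $P$ and
$$J_\varepsilon(P,Q)\le\Phi_\varepsilon(\hat Q)-\varepsilon\,\mathbb E\,\mathcal E(\bar X)\le\mathcal V_\varepsilon.\tag{4}$$

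*Proof.* Let $K_t=\int_0^t\mathbb E[|A_s|\wedge m\mid\mathcal Y_s]\,ds$. Then
$$\mathbb EK_T^2=2\,\mathbb E\!\int_0^T K_t\,(|A_t|\wedge m)\,dt\le2\,\|K_T\|_{L^2}\Big\|\int_0^T|A_t|\,dt\Big\|_{L^2}.$$
Letting $m\to\infty$ shows that $\int|\bar A_t|\,dt\in L^2$.

The process $I=Z+\int(A-\bar A)\,dt$ is a continuous $(\mathcal Y_t)$-martingale with the same quadratic variation as $Z$. By Lévy's theorem it is a Brownian motion. It follows that $\hat Q$ is a strategy in $\Pi$.

If $\bar A=0$, then $Y=I$ and $Q\in\Pi$. Conversely, if $Q\in\Pi$, then $\bar X=Y-I$ is a continuous martingale of finite variation, so it vanishes.

Now let $P$ be rational for $Q$. Since $\xi\in L^2$, Doob's inequality and (S1) give admissibility. Conditioning on $\mathcal Y_t$ twice,
$$\mathbb E\int P_t\cdot A_t\,dt=\mathbb E\int P_t\cdot\bar A_t\,dt=\mathbb E[\xi\cdot\bar X_T].$$
Convexity gives
$$V(X_T,S)-\xi\cdot\bar X_T\le V(X_T-\bar X_T,S).$$
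This proves (4) for $\varepsilon=0$.

For $\varepsilon>0$ we may assume finite energy, since otherwise $J_\varepsilon=-\infty$. Orthogonality then gives $\mathbb E\,\mathcal E(X)=\mathbb E\,\mathcal E(X-\bar X)+\mathbb E\,\mathcal E(\bar X)$, and (4) follows. ∎

For linear payoffs, this bound reflects the view of informed profit as a maximal covariance [DM, BCEL].

Since $\bar A=0$ on $\Pi$, we also have, for **every** pricing rule $P$,
$$J_\varepsilon(P,Q)=\Phi_\varepsilon(Q)\quad\text{for all admissible strategies }Q\in\Pi.\tag{5}$$

## 5. Approximating causal couplings by trading

The next lemma has a counterpart for finite-state Markov sources in [BBEZ]. Here the coupling may depend on the noise $Z$, which also drives the order flow. We separate these two roles of $Z$ by a time-reversal argument.

**Lemma 4.** Finite-energy plans are weakly dense in $\Pi$.

*Proof.* Fix $\pi\in\Pi$ and an integer $k\ge2$. Take the following independent objects: a signal $S\sim\mu$, Brownian motions $Z$ and $B$, a vector $D_0\sim N(0,\mathrm{Id}/k)$, and uniform variables $\zeta_1,\dots,\zeta_k$.

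*Step 1: splitting the noise.* Let $D$ be the stationary Ornstein–Uhlenbeck process solving $dD=dB-dZ-kD\,dt$. Set
$$N_t=Z_t+k\int_0^tD_s\,ds,\qquad \tilde Z_t=B_t-k\int_0^tD_s\,ds=Z_t+D_t-D_0 .$$
We claim that $N$ and $\tilde Z$ are independent Brownian motions in their own filtrations.

Their sum is $B+Z$, which is independent of $D$. Their difference is
$$R_t=\tilde Z_t-N_t=D_t-D_0-k\int_0^tD_s\,ds.$$
The reversed process $\check D_t=D_{T-t}$ has the same law as $D$, and
$$R_{T-t}-R_T=\check D_t-\check D_0+k\int_0^t\check D_s\,ds.$$
The right side therefore has the law of $B-Z$. By time reversal of Brownian motion, so does $R$. The sum and the difference are thus independent Brownian motions of variance $2t$, which proves the claim.

Note that $N-Z$ has finite expected energy and that $\mathbb E|\tilde Z_t-Z_t|^2\le4n/k$.

*Step 2: sampling $\pi$ with input $\tilde Z$.* Let $\Delta=T/k$ and $t_j=j\Delta$. By (1), the $\pi$-conditional law of $Y_{t_j}$ given $(S,Z,Y_{t_1},\dots,Y_{t_{j-1}})$ depends on $(S,Z)$ only through $\mathcal G_{t_j}\otimes\mathcal C_{t_j}$.

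Sample these kernels successively, using the input $(S,\tilde Z)$ and the variables $\zeta_j$. This gives $y_0=0,y_1,\dots,y_k$ such that $(S,\tilde Z,(y_j))$ has the $\pi$-law of $(S,Z,(Y_{t_j}))$. Each $y_j$ uses $S$ and $\tilde Z$ only through information available at time $t_j$. The increments $\theta_j=y_j-y_{j-1}$ are i.i.d. $N(0,\Delta\,\mathrm{Id})$ and are independent of $N$.

*Step 3: following the sample with a delay.* Put $r=1/k$ and $Y=N$ on $[0,t_1]$. On $[t_j,t_{j+1}]$, for $1\le j<k$, solve
$$dY_t=dN_t+\frac{\sqrt{1+r}\,\theta_j-(Y_t-Y_{t_j})}{t_{j+1}+r\Delta-t}\,dt.$$
Each piece is an initial segment of a Brownian bridge of length $(1+r)\Delta$ with an independent $N(0,(1+r)\Delta\,\mathrm{Id})$ endpoint. Hence each piece is a Brownian motion. The pieces are independent, so $Y\sim\mathbb W$.

The drift above has mean square at most $n/(r\Delta)$. The randomization $(B,D_0,\zeta)$ is independent of $(S,Z)$. Therefore the law $Q_k$ of $(S,Z,Y)$ is a finite-energy plan in $\Pi$.

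The errors $e_j=\sqrt{1+r}\,\theta_j-(Y_{t_{j+1}}-Y_{t_j})$ are independent with law $N(0,r\Delta\,\mathrm{Id})$. Thus
$$Y_{t_{j+1}}-y_j=Y_{t_1}+(\sqrt{1+r}-1)\,y_j-\sum_{i=1}^j e_i$$
has mean square $O(1/k)$, uniformly in $j$.

Together with the bound on $\tilde Z-Z$, this shows that the finite-dimensional laws of $(Z,Y)$, jointly with $S$, converge to those of $\pi$. Compactness of $\Pi$ gives $Q_k\to\pi$. ∎

## 6. The transport price deters every deviation

A deviation played with small probability can be concealed by slightly adjusting an optimal plan on the complementary event. To first order, the loss from this adjustment is at most what the deviation would pay at the rational price. The argument is in the spirit of the envelope theorem of [BS], and uses the Girsanov coupling of [F, L].

**Lemma 5.** Let $\pi$ maximize (T). Put $P=P^\pi$ and $\Gamma=\int_0^TP_t\cdot dY_t$, an Itô integral under $\mathbb W$.

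(a) Every tame plan $Q$ satisfies $\Phi_\varepsilon(Q)-\mathbb E^Q\Gamma(Y)\le\mathcal V_\varepsilon$.

(b) Every admissible strategy $Q$ satisfies $J_\varepsilon(P,Q)\le\mathcal V_\varepsilon$.

*Proof of (a).* We may assume $\Phi_\varepsilon(Q)>-\infty$. Let $0\le L_t\le m$ be the density process of the $Q$-law of $Y$ with respect to $\mathbb W$. By martingale representation, $L=1+\int\ell\cdot dY$ with $\ell\in\mathbb L^2$. The Itô isometry gives
$$\mathbb E^Q\Gamma(Y)=\langle P,\ell\rangle_{\mathbb L^2}.$$

For $0<\delta\le1/(2m)$, define
$$\nu_\delta=\frac{1-\delta L_T}{1-\delta}\,\mathbb W,\qquad b_t=-\frac{\delta\,\ell_t}{1-\delta L_t}.$$
Then $\nu_\delta$ is a probability with $\frac12\mathbb W\le\nu_\delta\le2\mathbb W$. By Girsanov's theorem, $\Psi(y)=y-\int b_t(y)\,dt$ is a $(\mathcal C_t)$-Brownian motion under $\nu_\delta$.

Let $\kappa(w,dy)$ be the conditional law of $y$ given $\Psi(y)=w$. The increments of $\Psi$ after $t$ are independent of $\mathcal C_t$. Hence, for $O\in\mathcal C_t$, the function $\kappa(\cdot,O)$ is $\mathcal C_t$-measurable up to $\mathbb W$-null sets.

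Draw $(S,Z,Y)\sim\pi$, and then $Y'\sim\kappa(Y,\cdot)$. The measurability just noted and (1) show that the law $\pi_\delta$ of $(S,Z,Y')$ is a plan. Moreover,
$$Y'\sim\nu_\delta,\qquad Y'=Y+h,\qquad \dot h_t=b_t(Y').$$
By the choice of $\nu_\delta$, the mixture $\delta Q+(1-\delta)\pi_\delta$ lies in $\Pi$. Therefore
$$\delta\,\Phi_\varepsilon(Q)+(1-\delta)\,\Phi_\varepsilon(\pi_\delta)\le\mathcal V_\varepsilon.\tag{6}$$

We have $|\dot h|\le2\delta|\ell(Y')|$ and $|\dot h+\delta\ell(Y')|\le2m\delta^2|\ell(Y')|$. So $\|h\|\to0$ in probability as $\delta\to0$, and Lemma 1 gives
$$\Big(\mathbb E\int|\dot h_t+\delta\,\ell_t(Y)|^2dt\Big)^{1/2}=o(\delta).$$

If $\varepsilon>0$, then $\pi$ has finite energy, and its trading rate $A^\pi$ satisfies $\mathbb E[A^\pi_t\mid\mathcal Y_t]=0$ by Lemma 3. If $\varepsilon=0$, omit the terms containing $\varepsilon$ below. Convexity of $V$ gives
$$\begin{aligned}
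\Phi_\varepsilon(\pi_\delta)&\ge\mathcal V_\varepsilon+\mathbb E\int(\xi-\varepsilon A^\pi_t)\cdot\dot h_t\,dt-\varepsilon\,\mathbb E\,\mathcal E(h)\\
&=\mathcal V_\varepsilon-\delta\,\mathbb E^\pi\!\int(\xi-\varepsilon A^\pi_t)\cdot\ell_t(Y)\,dt+o(\delta)\\
&=\mathcal V_\varepsilon-\delta\,\langle P,\ell\rangle_{\mathbb L^2}+o(\delta).
\end{aligned}$$
Substitute this in (6), divide by $\delta$, and let $\delta\to0$. This proves (a).

*Proof of (b).* First let $Q$ be a tame admissible strategy, with $L$ and $\ell$ as above. By Girsanov's theorem for absolutely continuous measures, $Y-\int(\ell/L)(Y)\,dt$ is a $(\mathcal Y_t)$-Brownian motion under $Q$. Comparing with Lemma 3 gives $\bar A=\ell/L$.

A nonnegative martingale is absorbed at zero, so $\ell=0$ a.e. on $\{L=0\}$. Hence
$$\mathbb E^Q\!\int P_t\cdot A_t\,dt=\mathbb E^Q\!\int P_t\cdot\frac{\ell_t}{L_t}\,dt=\langle P,\ell\rangle_{\mathbb L^2}.$$
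So (b) follows from (a) for tame strategies.

For a general admissible $Q$, condition (S2) gives a continuous density process $(L_t)_{t<T}$. For large $m$, put
$$\tau_m=\inf\{t:L_t(Y)\ge m\}\wedge(T-1/m).$$
By (S2), $L$ is $Q$-a.s. bounded on each $[0,t]$ with $t<T$. So $\tau_m\uparrow T$ $Q$-a.s.

Let $Q^m$ be obtained from $Q$ by ceasing to trade at $\tau_m$. Its order flow agrees with $Y$ until $\tau_m$ and then continues as an independent Brownian motion. This order flow has law $L_{\tau_m}\mathbb W\le m\mathbb W$. So $Q^m$ is tame, and
$$\mathbb E^Q\Big[V(X_{\tau_m},S)-\int_0^{\tau_m}\Big(P_t\cdot A_t+\frac\varepsilon2|A_t|^2\Big)dt\Big]\le\mathcal V_\varepsilon.$$
Let $m\to\infty$. Dominated convergence applies to the payoff by (3) and (S1), and to the payment by admissibility. Monotone convergence applies to the cost. ∎

## 7. No other price does

**Lemma 6.** Let $Q_k\in\Pi$ have finite energy, with $\Phi_\varepsilon(Q_k)\to\mathcal V_\varepsilon$. If a pricing rule $P$ satisfies $\sup_QJ_\varepsilon(P,Q)\le\mathcal V_\varepsilon$, then $P^{Q_k}\to P$ in $\mathbb L^2$.

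*Proof.* We add to $Q_k$ a small trade in the direction of the mispricing. Put $F^k=P^{Q_k}-P$ and $u=F^k/|F^k|$, with $u=0$ where $F^k=0$. For $\delta>0$, define on Wiener space
$$M_t=\exp\Big(-\delta\int_0^tu_s\cdot dY_s-\frac{\delta^2}2\int_0^t|u_s|^2ds\Big),\qquad \tau=\inf\{t:M_t\le\tfrac12\}\wedge T,$$
$$h_t=\delta\int_0^{t\wedge\tau}u_s\,ds,\qquad Y'=Y+h.$$

Under $M_\tau\mathbb W$, the process $Y'$ is a Brownian motion. Since $M_\tau\ge\frac12$, its law under $\mathbb W$ is at most $2\mathbb W$. Doob's inequality gives
$$\mathbb W(\tau<T)\le4(e^{\delta^2T}-1).\tag{7}$$

Let $Q'$ be the law of $(S,Z,Y')$ under $Q_k$. It is tame and has finite energy, so it is admissible.

Both $\dot h_t$ and $P_t(Y')$ are $\mathcal Y_t$-measurable, and $\mathbb E[A_t\mid\mathcal Y_t]=0$ under $Q_k$. Hence
$$\mathbb E\int\dot h_t\cdot A_t\,dt=\mathbb E\int P_t(Y')\cdot A_t\,dt=0.$$
By convexity of $V$,
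$$\mathcal V_\varepsilon\ge J_\varepsilon(P,Q')\ge\Phi_\varepsilon(Q_k)+\mathbb E\int\big(P^{Q_k}_t(Y)-P_t(Y')\big)\cdot\dot h_t\,dt-\frac{\varepsilon\delta^2T}2 .$$
Rearranging,
$$\mathbb E\int_0^\tau|F^k_t|\,dt\le\frac{\mathcal V_\varepsilon-\Phi_\varepsilon(Q_k)}\delta+\frac{\varepsilon\delta T}2+\mathbb E\int_0^T|P_t(Y')-P_t(Y)|\,dt.$$

Since $\|h\|\le\delta T$, Lemma 1 shows that the last term tends to zero with $\delta$, uniformly in $k$. The $F^k$ are bounded in $\mathbb L^2$. So, by (7) and Cauchy–Schwarz, $\mathbb E\int_\tau^T|F^k_t|\,dt$ also tends to zero with $\delta$, uniformly in $k$.

Letting $k\to\infty$ and then $\delta\to0$ gives $F^k\to0$ in $L^1(dt\otimes\mathbb W)$. Finally, $|\xi|^2$ is uniformly integrable over $\Pi$, and by Jensen's inequality so are the functions $|P^{Q_k}|^2$. The convergence therefore holds in $\mathbb L^2$. ∎

### Proof of Theorem B

Maximizers exist by Lemma 2. Fix finite-energy plans $Q_k\in\Pi$ with $\Phi_\varepsilon(Q_k)\to\mathcal V_\varepsilon$. For $\varepsilon>0$, take a fixed maximizer. For $\varepsilon=0$, use Lemmas 2 and 4.

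By (5), $\sup_QJ_\varepsilon(P,Q)\ge\mathcal V_\varepsilon$ for every $P$. By Lemma 6, at most one rule gives equality, namely $\lim_kP^{Q_k}$. By Lemma 5, $P^\pi$ gives equality for every maximizer $\pi$. This proves parts 1 and 2.

If $(P,Q)$ is an equilibrium, part 2 and (4) give
$$\mathcal V_\varepsilon\le\sup_{Q'}J_\varepsilon(P,Q')=J_\varepsilon(P,Q)\le\Phi_\varepsilon(\hat Q)-\varepsilon\,\mathbb E\,\mathcal E(\bar X)\le\mathcal V_\varepsilon.\tag{8}$$
Equality holds throughout. Hence $P=P^\varepsilon$, the profit is $\mathcal V_\varepsilon$, and the strategy $\hat Q$ maximizes (T).

Conversely, suppose a maximizer $\pi$ is a strategy. Then $P^\varepsilon$ is rational for it, so it is admissible by Lemma 3. It earns $\mathcal V_\varepsilon$ by (5), which is optimal by part 2. ∎

## 8. Proof of Theorem C

**Part 1.** For $\varepsilon>0$, every maximizer has finite energy and is therefore a strategy. By Theorem B it is an equilibrium strategy. Conversely, (8) forces $\bar X=0$ in any equilibrium, so $Q=\hat Q$ is a maximizer.

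Now let the payoff be linear, so that $\Phi_0=\mathbb E[v\cdot Y_T]$ on $\Pi$. Let $Q$ be a maximizer, and put $\tilde A_t=\mathbb E[A_t\mid S,\mathcal Y_t]$. By (1), $\mathcal F_t$ is conditionally independent of $S$ given $\mathcal G_t$. Hence $\tilde A_t=\mathbb E[A_t\mid\mathcal G_t\vee\mathcal Y_t]$.

The process $\tilde Z=Y-\int\tilde A\,dt$ is thus adapted to $(\mathcal G_t\vee\mathcal Y_t)$. As in Lemma 3, it is a Brownian motion for $(\sigma(S)\vee\mathcal Y_t)$. For bounded measurable $f_1,f_2$, it follows that
$$\mathbb E\big[f_1(S)f_2(\tilde Z_{t+\cdot}-\tilde Z_t)\mid\mathcal G_t\vee\mathcal Y_t\big]=\mathbb E[f_1(S)\mid\mathcal G_t]\;\mathbb Ef_2(\tilde Z_{t+\cdot}-\tilde Z_t).$$
So the law of $(S,\tilde Z,Y)$ satisfies (1) and belongs to $\Pi$. It has the same value of $\mathbb E[v\cdot Y_T]$ as $Q$, and strictly smaller energy unless $A=\tilde A$.

Optimality therefore gives $A=\tilde A$. In particular, $Z$ is the martingale part of $Y$ in the filtration $(\sigma(S)\vee\mathcal Y_t)$, so $Q$ is determined by the law $\rho$ of $(S,Y)$.

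We now use Föllmer's formula [F]. If a process is a Brownian motion plus a finite-energy drift in its own filtration, then its relative entropy with respect to $\mathbb W$ equals the expected energy of the drift. Applied conditionally on $S$, this gives
$$\Phi_\varepsilon(Q)=\int v\cdot y_T\,d\rho-\varepsilon\,\mathrm{Ent}(\rho\mid\mu\otimes\mathbb W)$$
for every maximizer $Q$. The right side is strictly concave in $\rho$, and the maximizers form a convex set. So there is only one maximizer.

**Part 2.** Let $0=t_0<\dots<t_q=T$ be the partition, and let $\pi$ be a maximizer. For $t_j\le t<t_{j+1}$, condition (1) makes $\mathcal Y_t$ conditionally independent of $S$ given $\mathcal G_{t_j}$. By continuity of $Y$, the same holds for $(Y_{t_1},\dots,Y_{t_{j+1}})$.

Using independent uniform variables $\zeta$, we can therefore sample $y_1,\dots,y_q$ successively so that:

- $y_{j+1}$ is measurable with respect to $\mathcal G_{t_j}\vee\sigma(\zeta)$;
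- $(S,(y_j))$ has the $\pi$-law of $(S,(Y_{t_j}))$.

Take $Z$ independent of $(S,\zeta)$, and trade at the rate
$$A_t=\frac{y_{j+1}-Y_t}{t_{j+1}-t},\qquad t_j\le t<t_{j+1}.$$
Then $Y$ interpolates the Gaussian random walk $(y_j)$ by independent Brownian bridges, so $Y\sim\mathbb W$. The norm $\|A_t\|_{L^2}=\sqrt{n/(t_{j+1}-t)}$ is integrable in $t$, so (S1) holds.

We have built a strategy in $\Pi$ with the same value of $\mathbb E[v\cdot Y_T]$ as $\pi$. Theorem B(4) applies.

**Part 3.** Every finite-energy $Q\in\Pi$ satisfies $\liminf_{\varepsilon\to0}\mathcal V_\varepsilon\ge\Phi_0(Q)$. Since $\mathcal V_\varepsilon\le\mathcal V_0$, Lemmas 2 and 4 give $\mathcal V_\varepsilon\to\mathcal V_0$. By (5),
$$\mathcal V_\varepsilon\le\Phi_0(Q^\varepsilon)=J_0(P^0,Q^\varepsilon)\le\mathcal V_0=\sup_QJ_0(P^0,Q).$$
Now apply Lemma 6 with zero cost to the rule $P^0$ and any sequence $Q^{\varepsilon_k}$ with $\varepsilon_k\downarrow0$. This gives $P^{\varepsilon_k}=P^{Q^{\varepsilon_k}}\to P^0$. ∎

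## 9. Proof of Theorem A

**Part 1.** Information is static. So any coupling of $v$ with a Brownian motion $Y$, together with an independent $Z$, is a plan in $\Pi$. On $\Pi$ we have $\Phi_0=\mathbb E[v\cdot Y_T]$. By Brenier's theorem, a plan in $\Pi$ is a maximizer exactly when $v=\nabla\phi(Y_T)$. Hence $P^0_t(Y)=H(t,Y_t)$, and Theorem B(3) applies.

**Part 2.** We first show that $H(t,\cdot)$ is injective for $0<t<T$. Suppose $H(t,y+e)=H(t,y)$ with $e\ne0$. The nonnegative function $x\mapsto(\nabla\phi(x+e)-\nabla\phi(x))\cdot e$ then has zero integral against a Gaussian density, so it vanishes a.e.

On almost every line parallel to $e$, the derivative of $\phi$ along the line is thus monotone and periodic, hence constant. A finite convex function has the same asymptotic slope along parallel lines. So $e\cdot\nabla\phi$ is a.e. constant, and $v$ lies in a hyperplane. This contradicts the hypothesis.

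Now let $(P,Q)$ be an equilibrium. By (8), $\hat Q$ is a maximizer, so $v=\nabla\phi(I_T)$. Since $I$ is a $(\mathcal Y_t)$-Brownian motion, for a.e. $t$ we have
$$H(t,Y_t)=P_t(Y)=\mathbb E[v\mid\mathcal Y_t]=H(t,I_t)\qquad Q\text{-a.s.}$$
The first equality uses part 1 and (S2). Injectivity and path continuity give $Y=I$.

**Part 3.** In any equilibrium, $Y$ is a Brownian motion. So
$$Y_t-\int_0^t\frac{Y_T-Y_s}{T-s}\,ds$$
is a martingale for $(\sigma(Y_T)\vee\mathcal Y_t)$. Because $v$ is a function of $Y_T$, we can project this decomposition on the smaller filtration $(\sigma(v)\vee\mathcal Y_t)$. Projecting $Y=Z+\int A\,dt$ on the same filtration and comparing drifts shows that $\mathbb E[A_t\mid v,\mathcal Y_t]$ equals the right side of (2). So there is at most one equilibrium strategy in feedback form.

Conversely, take $Y\sim\mathbb W$ and $v=\nabla\phi(Y_T)$, and define $A$ by (2). Then $Z=Y-\int A\,dt$ is a Brownian motion for $(\sigma(v)\vee\mathcal Y_t)$. Also $\|A_t\|_{L^2}\le\sqrt{n/(T-t)}$. This gives a strategy that maximizes (T), and hence an equilibrium. ∎

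**Remark.** For $\varepsilon=0$, the uniqueness statements remain true if the insider may not randomize. The only deviations they use are the strategies of Lemma 4 and their perturbations in Lemma 6. These depend on a randomization that is independent of $(S,Z)$ and can be drawn at time $0$. By Fubini's theorem they are mixtures of admissible pure strategies. So a bound on the profit of pure deviations also bounds theirs.

## 10. Proof of Proposition D

**Part 1.** On $\Pi$ we have $\Phi_0=\mathbb E[W_TY_T]\le T$, with equality for $Y=W$. So every maximizer has $Y_T=W_T$. Causality then gives
$$\mathbb E[Y_tW_t]=\mathbb E[Y_tW_T]=\mathbb E[Y_tY_T]=t.$$
Hence $Y=W$, and $X=W-Z$ is not absolutely continuous. By Theorem B(4), there is no equilibrium. Instantaneous revelation of this kind also appears in [CS].

**Part 2.** Let $\pi$ be a maximizer. Put $\Xi_t=\beta-Z_t$, so that $\beta+X_T=Y_T+\Xi_T$.

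*Step 1: the potential depends only on $Y_T$.* The rule $P^0$ is an $L^2$-bounded martingale under $\mathbb W$. If it is a function of $(t,Y_t)$, its terminal value is measurable with respect to $\bigcap_{t<T}\sigma(Y_s:s\ge t)$. By Blumenthal's law for the reversed Brownian bridge, this σ-field equals $\sigma(Y_T)$ up to null sets.

Write the terminal value as $\psi'(Y_T)$, where $\psi$ is locally absolutely continuous and $\mathbb E\psi(Y_T)=0$. The Clark–Ocone formula gives $\Gamma=\psi(Y_T)$. By Lemma 5(a),
$$\mathbb E^Q[U(Y_T+\Xi_T)-\psi(Y_T)]\le\mathcal V_0\quad\text{for every tame plan }Q.\tag{9}$$

*Step 2: the terminal coupling is monotone.* Fix a bounded continuous $f$ and a small $\delta>0$. On $[0,T-\delta]$, let $Y$ be an independent Brownian motion conditioned on $|Y_{T-\delta}|\le1$. Continue it by an independent Brownian bridge to a uniform point of $[f(\Xi_{T-\delta}),f(\Xi_{T-\delta})+\delta]$.

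The pair $(Y_{T-\delta},Y_T)$ has a bounded density with compact support, so this plan is tame. Letting $\delta\to0$ in (9), with domination from (3), gives
$$\mathbb E\big[U(f(\Xi_T)+\Xi_T)-\psi(f(\Xi_T))\big]\le\mathcal V_0.$$
By bounded approximation, this extends to bounded Borel $f$.

Let $f$ select the best of finitely many rationals, and let this finite set increase to $\mathbb Q$. Monotone convergence gives
$$\mathbb E\sup_y\,[U(y+\Xi_T)-\psi(y)]\le\mathcal V_0=\mathbb E^\pi[U(Y_T+\Xi_T)-\psi(Y_T)].$$
So $Y_T$ attains the supremum $\pi$-a.s.

Strict convexity of $U$ makes $U(y+x)$ strictly supermodular, so the maximizers $y$ are nondecreasing in $x$. Both $\Xi_T$ and $Y_T$ have smooth positive densities. Therefore $Y_T=F(\Xi_T)$ $\pi$-a.s. for a smooth bijection $F$ with $F'>0$.

*Step 3: causality makes $F$ affine.* Fix $t\in(0,T)$. Put $a=T-t$, and let $p_a$ be the density of $N(0,a)$. Since $Y$ is a Brownian motion, the conditional density of $\Xi_T$ given $Y_t=y$ is
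$$x\mapsto F'(x)\,p_a(F(x)-y).$$
On the other hand, $Z_T-Z_t$ is independent of $\mathcal F_t$. So for a.e. $y$, this density is the convolution of $p_a$ with a probability measure. Multiplied by $e^{x^2/(2a)}$, such a convolution is the Laplace transform of a positive measure, and hence is log-convex.

Thus, for a.e. $y$, the function
$$x\mapsto\log F'(x)+\frac{x^2-F(x)^2}{2a}+\frac{y\,F(x)}a$$
is convex. Dividing by $|y|$ and letting $y\to\pm\infty$ shows that both $F$ and $-F$ are convex.

So $F$ is affine, and $\beta-Z_T$ is Gaussian. Dividing characteristic functions shows that $\beta$ is Gaussian or constant. ∎
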